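\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{{\mathrm{per}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

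\begin{document}
\title[Localization on cyclic coverings]{Anderson localization at all energies on infinite cyclic covering manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anderson localization, random metrics, Schr\"odinger operators on manifolds, waveguides, conductance}

\begin{abstract}
We study alloy-type random operators on infinite cyclic coverings of closed manifolds and on periodic waveguides. Either the potential or the metric is random. We prove that almost surely the whole spectrum is pure point, with exponentially decaying eigenfunctions, however weak the disorder.

In particular, the continuum Anderson model on a strip is localized at all energies, without a covering condition. The proof uses no transfer matrices. It shows that the conductance of the infinite system is non-random, and then that it vanishes.
\end{abstract}
\maketitle

\section{Introduction}

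This paper is about the spectral type of random operators on manifolds that are periodic in one direction. Lenz, Peyerimhoff, Post and Veseli\'c \cite{LPPV} studied two alloy-type models on covering manifolds, one with a random potential (RAP) and one with a random metric (RAM). They proved Wegner estimates for both. Such estimates are a first step towards \emph{localization}, that is, almost sure pure point spectrum with exponentially decaying eigenfunctions. They do not decide where localization occurs, or whether there is a mobility edge. We settle both questions when the covering group is $\ZZ$.

Physics predicts that a disordered wire of any finite thickness is localized at every energy. This is a theorem on the line \cite{GMP,DSS} and on discrete strips \cite{DLS,KLS,MS}, and it is known in certain energy ranges for matrix-valued operators on the line, see the survey \cite{Bou}. These systems have finitely many channels, and the proofs rest on products of random matrices. A strip $\RR\times(0,1)$ in the continuum has infinitely many channels, and the Cauchy problem that would define its transfer matrix is ill-posed. For continuum waveguides, localization has been obtained near spectral edges by multiscale analysis, see e.g.\ \cite{KS,BV}. We know of no earlier all-energy result for general alloy-type potentials on a continuum strip, or for the model RAM. Pure point spectrum at every disorder was recently announced for the Anderson model on $\ZZ^2$ with uniformly distributed potential \cite{OAI}. That result concerns a lattice operator and is not used here.

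Our main result, Theorem~\ref{t-loc}, is localization on the whole energy axis for both models, on every infinite cyclic covering. The single site potential may have arbitrarily small support. Theorem~\ref{t-green} gives exponential decay of the Green's function at almost every energy, for every coupling distribution with bounded infinite support.

The proof starts from the conductance between the two ends of the manifold. Current is conserved, so the conductance is translation invariant and hence almost surely constant. It is also a meromorphic function of any finite block of coupling constants. It therefore keeps its value when we insert couplings that never occur in the model, even complex ones. Suitable insertions are arbitrarily opaque, so the conductance is zero. In a system of linear growth, this is enough to force exponential decay.

Several ingredients are borrowed. The formula for the conductance is that of Fisher and Lee \cite{FL}; for its relation to absolutely continuous spectrum on the line see \cite{BJLP}. Playing a local modification against a zero-one law is familiar from percolation \cite{NS}. The use of gaps of periodic configurations goes back to Kotani \cite{K1}. The passage from one length scale to exponential decay is related to the finite volume criteria of \cite{ASFH}. The last step is the spectral averaging argument of \cite{DLS,K2,SW}. For metrics we apply it to a weighted form of the scaling vector field of \cite[Lemma~5.1]{LPPV}, compare \cite{Kl}.

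Section~\ref{s-model} contains the models and the results. In Section~\ref{s-barrier} we construct opaque periodic blocks, and in Section~\ref{s-cond} we show that the conductance vanishes. Sections~\ref{s-green} and~\ref{s-loc} complete the proofs of the two theorems. Local elliptic estimates and facts on boundary values of resolvents are collected in the appendix.

\section{Model and results}\label{s-model}

We work in the following \emph{geometric setting}. Let $(Y,g_0)$ be a connected smooth Riemannian manifold of dimension $d$. Let $T$ be an isometry that generates a free, properly discontinuous and cocompact action of $\ZZ$. Let $X\subset Y$ be a non-empty, connected, $T$-invariant open set, for instance $X=Y$. We write $L^2=L^2(X)$ and $\cQ=H^1_0(X)$, and $\Delta\le0$ is the Dirichlet Laplacian on $X$. For a function $f$ on $Y$ put $f_n=f\circ T^{-n}$.

A partition of unity yields a smooth proper function $\xi\colon Y\to\RR$ with $\xi\circ T=\xi+1$. A \emph{slab} is a set $X_J=\{x\in X\mid \xi(x)\in J\}$, where $J$ is an interval. We denote the indicator function of $X_{(n-1,n+2)}$ by $\chi_n$.

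The \emph{coupling constants} $\omega=(\omega_n)_{n\in\ZZ}$ have the distribution $\PP=\mu^{\otimes\ZZ}$, where $\mu$ is a compactly supported probability measure on $\RR$. The shift $(S\omega)_n=\omega_{n+1}$ and its non-zero powers are ergodic.

\begin{dfn}[RAP]
Let $V_\per$ be bounded, real and $T$-invariant. Let $v\ge0$ be bounded with compact support in $Y$, and suppose that $v$ has a positive lower bound on some non-empty open set $O\subset X$. The model RAP is
\[
H_\omega=-\Delta+V_\per+\sum_{n\in\ZZ}\omega_nv_n .
\]
\end{dfn}

\begin{dfn}[RAM]
Let $X=Y$ and $d\ge2$. Let $0\le u\in C_c^\infty(Y)$ satisfy $\sum_nu_n>0$ everywhere. The model RAM is $H_\omega=-\Delta_{g_\omega}$, where
\[
g_\omega=\alpha_\omega g_0,\qquad \alpha_\omega=\sum_{n\in\ZZ}e^{\omega_n}u_n .
\]
\end{dfn}

\begin{thm}[Localization at all energies]\label{t-loc}
Consider RAP with a measure $\mu$ that is not purely singular, or RAM with a measure $\mu$ that has a density of bounded variation. Then almost surely $H_\omega$ has pure point spectrum, and for every eigenfunction $\psi$ there are $C,\gamma>0$ such that
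\[
\|\chi_n\psi\|\le Ce^{-\gamma|n|}\qquad\text{for all } n\in\ZZ .
\]
\end{thm}

\begin{exm}
Every bounded domain $Q\subset\RR^{d-1}$ embeds isometrically in a flat torus. So Theorem~\ref{t-loc} applies to the waveguide $X=\RR\times Q$, and in particular to the strip $\RR\times(0,1)$. It also applies to periodically bent or perforated waveguides. No regularity of $\partial X$ is needed.
\end{exm}

We treat both models in a common form. A \emph{configuration} is a bounded sequence $\omega\in\CC^\ZZ$ with $\sup_n|\Im\omega_n|<\pi/2$. We put
\[
L_\omega(z)=-\Delta+W_\omega-z\rho_\omega,\qquad G_\omega(z)=L_\omega(z)^{-1},
\]
where $L_\omega(z)$ has domain $\dom\Delta$ and
\begin{align*}
W_\omega&=V_\per+\textstyle\sum_n\omega_nv_n, &\rho_\omega&=1 &&\text{for RAP},\\
W_\omega&=\alpha_\omega^{-(d-2)/4}\,\Delta\alpha_\omega^{(d-2)/4}, &\rho_\omega&=\alpha_\omega &&\text{for RAM}.
\end{align*}
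Since $\Re\alpha_\omega>0$, these bounded functions depend holomorphically on the couplings. For RAM and real $\omega$, multiplication by $\alpha_\omega^{d/4}$ takes $-\Delta_{g_\omega}$ unitarily to $\rho^{-1/2}(-\Delta+W)\rho^{-1/2}$. We identify $H_\omega$ with this operator on $L^2$. In both models we then have $G(z)=\rho^{-1/2}(H-z)^{-1}\rho^{-1/2}$.

\begin{thm}[Decay of the Green's function]\label{t-green}
Consider RAP or RAM, and assume that $\supp\mu$ is infinite. For Lebesgue almost every $E\in\RR$ there is $\gamma(E)>0$ such that, almost surely, the norm limits below exist and
\begin{equation}\label{e-decay}
\|\chi_mG_\omega(E+i0)\chi_n\|\le C_{\delta,E,\omega}\,e^{\delta(|m|+|n|)-\gamma(E)|m-n|}
\end{equation}
for all $\delta>0$ and $m,n\in\ZZ$. Almost surely $H_\omega$ has no absolutely continuous spectrum.
\end{thm}

\begin{rem}
For the group $\ZZ$, Theorem~\ref{t-loc} covers the model RAM exactly as defined in \cite{LPPV}. The condition $d\ge2$ is necessary, since for $d=1$ every $(Y,g_\omega)$ is isometric to the line. In RAP we drop the covering condition and the bounded density assumed in \cite{LPPV}, but we take $v$ bounded and the metric periodic. We prove nothing about finitely supported $\mu$, dynamical localization, or groups of faster growth.
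\end{rem}

We close this section with some notation. Fix $r\in\NN$ such that $v$, respectively $u$, is supported in $\{|\xi|<r\}$. Fix a smooth $\vartheta\colon\RR\to[0,1]$ with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$, and put $\vartheta_n=\vartheta(\xi-n)$. A \emph{cutoff} is a smooth compactly supported function of $\xi$.

We say that $\psi$ \emph{solves $L(z)\psi=f$ on} an open interval $J$ if the equation holds weakly in $X_J$ and $\varphi\psi\in\cQ$ for all cutoffs $\varphi$ supported in $J$. The Dirichlet restrictions to $X_J$ are denoted by $H_J$ and $G_J(z)$. Since $G_J$ equals its transpose, $\|\chi_mG_J\chi_n\|=\|\chi_nG_J\chi_m\|$.

We write $z=E+i\eta$ and $p=d+1$. The Schatten ideals are $\cJ_k$, and $\det_p$ is the regularized determinant on $1+\cJ_p$ \cite[Ch.~9]{Si}. Unless stated otherwise, constants $C,c$ are uniform for $z$ and real $\omega$ in bounded sets, and do not depend on positions or on $J$.

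\section{Periodic operators and barriers}\label{s-barrier}

\begin{dfn}
Let $I$ be an open interval. A periodic configuration $\beta$, required to be real in the case of RAM, is a \emph{barrier for $I$} if the following holds for both $\beta$ and $\bar\beta$.
\begin{enumerate}
\item[(B1)] $L_\beta(E)$ is invertible for all $E\in I$.
\item[(B2)] $L_\beta(z)$ is invertible on a connected open subset $D$ of the upper half-plane. The set $D$ contains an upper half-disc around each point of $I$, and $\inf_D\Re z=-\infty$.
\end{enumerate}
\end{dfn}

The values of $\beta$ need not lie in $\supp\mu$.

\begin{prp}\label{p-exist}
In both models, $\RR\setminus\{0\}$ is covered by countably many intervals that have a barrier.
\end{prp}

\begin{proof}
\emph{RAP.} Take $\beta_n=i$ or $\beta_n=-i$ for all $n$, and let $E\in\RR$. The Floquet fibers of $L_\beta(E)$ have compact resolvent and depend continuously on the quasi-momentum. Suppose a fiber annihilates $\psi$. Taking imaginary parts gives $\int\sum_nv_n|\psi|^2=0$ over a period, so $\psi$ vanishes on $O$. By unique continuation \cite{Ar} and connectedness of $X$, we get $\psi=0$. Hence $L_\beta(E)$ is invertible for all real $E$. Invertibility is an open condition, so (B2) holds with $I=\RR$.

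\emph{RAM.} For real $\beta$ we may take $D$ to be the upper half-plane. Thus $\beta$ is a barrier for every interval in the resolvent set of $H_\beta$, in particular for $(-\infty,0)$. Adding $s$ to all couplings multiplies the spectrum by $e^{-s}$. So it suffices to find one periodic $\beta$ with a spectral gap in $(0,\infty)$.

Let $\nu$ be a large integer. Put $e^{\beta_nd/2}=\nu^2$ for $n\in\nu\ZZ$, and $\beta_n=0$ otherwise. The Floquet eigenvalues for the period $\nu$ are the min-max values of
\[
\int\alpha_\beta^{(d-2)/2}|\nabla\psi|^2\Big/\int\alpha_\beta^{d/2}|\psi|^2 ,
\]
where $\psi$ is a Bloch function and we integrate over $\{-\nu/2\le\xi<\nu/2\}$. In this region $c\le\alpha_\beta^{d/2}\le C\nu^2$, and $\alpha_\beta\le C$ for $|\xi|\ge r$. Moreover $\alpha_\beta^{d/2}\ge c\nu^2$ on a fixed open set.

Take $\psi=1$ for $|\xi|\le r$ and $\psi=0$ for $|\xi|\ge\nu/4$, with $|\nabla\psi|\le C/\nu$. This shows that the first eigenvalue is at most $C\nu^{-3}$, for every quasi-momentum.

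Now let $\psi$ have mean zero on a fixed ball near $\xi=0$. Chaining Poincar\'e inequalities from cell to cell gives $\|\chi_n\psi\|^2\le C(1+|n|)\int|\nabla\psi|^2$ for $|n|\le\nu$. So the denominator is at most $C\nu^2\int|\nabla\psi|^2$. Since $d\ge2$, the numerator is at least $c\int|\nabla\psi|^2$. We imposed one linear condition, so the second eigenvalue is at least $c\nu^{-2}$. For large $\nu$ there is a gap.
\end{proof}

For a real configuration $\omega$ and $q\in\CC^N$, let $\omega[q]$ be obtained by inserting $q$ between the positions $0$ and $1$:
\[
\omega[q]_n=\omega_n\ \ (n\le0),\qquad \omega[q]_n=q_n\ \ (1\le n\le N),\qquad \omega[q]_n=\omega_{n-N}\ \ (n>N).
\]
The coefficients of $L_{\omega[q]}$ depend on $q$ only in $\{1-r<\xi<N+r\}$. The slabs of $\chi_a$ and $\chi_b$ lie outside this region for
\begin{equation}\label{e-ab}
a=-r-2,\qquad b=N+r+2 .
\end{equation}

The next proposition says that a long piece of a barrier is opaque. For one of the two signs of $\Im\beta$ the piece amplifies waves, so dissipativity is of no help. We use (B2) instead.

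\begin{prp}\label{p-opaque}
Let $\beta$ be a barrier for $I$ with period $\nu$, and let $\omega$ be a real configuration. For almost every $E\in I$ there are $C,c>0$ such that the following holds for all large $N\in\nu\NN$ and $q=(\beta_1,\dots,\beta_N)$. The operator $L_{\omega[q]}(E+i\eta)$ is invertible for small $\eta>0$. The limit $\chi G_{\omega[q]}(E+i0)\chi$ exists in norm for the indicator $\chi$ of every bounded slab. Finally,
\[
\|\chi_aG_{\omega[q]}(E+i0)\chi_b\|\le Ce^{-cN}.
\]
\end{prp}

\begin{proof}
We build a parametrix from three pieces. Put $L=L_{\omega[q]}(z)$ and $L_0=L_\beta(z)$. Let $L_-$ belong to the real configuration that equals $\omega[q]$ for $n\le0$ and $\Re\beta$ for $n>0$. Let $L_+$ belong to the one that equals $\Re\beta$ for $n\le N$ and $\omega[q]$ for $n>N$. Write $G_j=L_j^{-1}$ for $z\in D$. Note that $L_-$ does not depend on $N$, and $L_+$ depends on $N$ only through a translation.

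Put $s=r+1$. Let $\one_-,\one_0,\one_+$ be the indicators of $\{\xi<s\}$, $\{s\le\xi<N-s\}$ and $\{\xi\ge N-s\}$, and put
\[
\varphi_-=1-\vartheta_s,\qquad\varphi_0=\vartheta_{s-1}-\vartheta_{N-s},\qquad\varphi_+=\vartheta_{N-s-1}.
\]
On $\supp\varphi_j$ we have $L=L_j+U_j$ with a bounded function $U_j$ that does not depend on $z$. Indeed, $U_0=0$, and $U_\pm$ is zero for RAM and comes from $\Im\beta$ for RAP. Then $P=\sum_j\varphi_jG_j\one_j$ satisfies
\[
LP=1+K,\qquad K=\sum_j\bigl([-\Delta,\varphi_j]+U_j\varphi_j\bigr)G_j\one_j .
\]
Let $\Xi_-$ and $\Xi_+$ be the indicators of $\{|\xi|\le s+1\}$ and $\{|\xi-N|\le s+1\}$, and put $\Xi=\Xi_-+\Xi_+$. Then $K=\Xi K$. We view $K\Xi$ as a $2\times2$ block operator on $\ran\Xi_-\oplus\ran\Xi_+$.

\emph{The diagonal blocks.} Up to translation, $K_\pm(z)=\Xi_\pm K\Xi_\pm$ does not depend on $N$. By Lemmas~\ref{l-local} and~\ref{l-bv}(a) and by (B1), these are holomorphic $\cJ_p$-valued functions on $D$, with non-tangential limits at almost every $E\in I$.

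As $\Re z\to-\infty$, coercivity gives $\|G_j\|_{L^2\to\cQ}\to0$, so $\|K_\pm(z)\|\to0$. Hence $\det_p(1+K_\pm(z))$ does not vanish identically on the connected set $D$. By the Luzin--Privalov theorem \cite[Ch.~III]{Ko}, a function that is holomorphic in a half-disc and has non-tangential limit zero on a set of positive measure vanishes identically. So $1+K_\pm(E+i0)$ is invertible for almost every $E\in I$. Fix such an $E$, at which the limits of Lemma~\ref{l-bv}(a) for $G_\pm$ exist on all bounded slabs.

\emph{The off-diagonal blocks.} We have $\Xi_\pm K\Xi_\mp=\Xi_\pm[-\Delta,\varphi_0]G_0\one_0\Xi_\mp$. Conjugation by $e^{c\xi}$ with small $|c|$ is a small perturbation of $L_0\colon\cQ\to\cQ^*$. So by (B1) these blocks are $O(e^{-cN})$, uniformly for $z$ near $E$. This is the Combes--Thomas argument.

It follows that, for large $N$ and small $\eta\ge0$, the operator $1+K\Xi$ has a uniformly bounded inverse, and
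\[
\|\Xi_-(1+K\Xi)^{-1}\Xi_+\|\le Ce^{-cN}.
\]
For $\eta>0$, a right inverse of $L$ is
\[
G=P\bigl(1-(1+K\Xi)^{-1}K\bigr).
\]
It is the inverse, because $L$ is a relatively compact perturbation of the invertible operator $L_{\omega[\Re q]}(z)$ and so has index zero. Each factor in $\chi G\chi$ is localized to a bounded slab and converges as $\eta\downarrow0$. Finally, the supports of the cutoffs give
\[
\chi_aG\chi_b=-\chi_aG_-\one_-\,\Xi_-(1+K\Xi)^{-1}\Xi_+\,K\chi_b .
\]
The two outer factors are bounded independently of $N$, which proves the estimate.
\end{proof}

\section{The conductance}\label{s-cond}

Let $\omega$ be real. The current of $\psi$ through the slab $X_{[n,n+1]}$ is
\[
j_n(\psi)=2\Im\int\bar\psi\,\nabla\vartheta_n\cdot\nabla\psi .
\]
Lemma~\ref{l-local} provides a self-adjoint trace class operator $\Lambda_n(z)=\chi_n\Lambda_n(z)\chi_n$ such that $j_n(\psi)=\langle\psi,\Lambda_n(z)\psi\rangle$ whenever $\psi$ solves $L(z)\psi=0$ on $(n-1,n+2)$. For $\eta>0$ and integers $b\ge a+3$ we define
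\[
\Phi^{a,b}(z,\omega)=\Tr\bigl(\Lambda_a(z)\,G(z)\,\Lambda_b(\bar z)\,G(z)^*\bigr).
\]

We call $(E,\omega)$ \emph{regular} if $\chi G_\omega(E+i0)\chi$ exists in $\cJ_p$ for all bounded slabs. Regular pairs form a shift invariant Borel set. By Lemma~\ref{l-bv}(a), it has full measure in $\RR\times\RR^\ZZ$.

\begin{lem}\label{l-cond}
For $\eta>0$ we have
\begin{equation}\label{e-HS}
\Phi^{a,b}(z,\omega)=4\eta^2\bigl\|(\rho(1-\vartheta_a))^{1/2}\,G(z)\,(\rho\vartheta_b)^{1/2}\bigr\|_{\cJ_2}^2 .
\end{equation}
For regular $(E,\omega)$, the limit $\Phi(E,\omega)=\Phi^{a,b}(E+i0,\omega)$ exists and does not depend on $a$ and $b$. For almost every $E$, it is almost surely equal to a constant $\Phi(E)$.
\end{lem}

\begin{proof}
Let $f$ be supported in $\{\xi\ge a+2\}$ and put $\psi=Gf$. The imaginary part of $\langle(1-\vartheta_a)\psi,L(z)\psi\rangle=0$ reads $j_a(\psi)=-2\eta\int\rho(1-\vartheta_a)|\psi|^2$. We argue in the same way with $G^*=G(\bar z)$ and $\vartheta_b$. This gives two identities of quadratic forms:
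\begin{align}
G^*\Lambda_a(z)G&=-2\eta\,G^*\rho(1-\vartheta_a)G&&\text{on }L^2(\{\xi\ge a+2\}),\label{e-flux1}\\
G\Lambda_b(\bar z)G^*&=-2\eta\,G\rho\vartheta_bG^*&&\text{on }L^2(\{\xi\le b-1\}).\label{e-flux2}
\end{align}
Insert \eqref{e-flux2} into the definition of $\Phi^{a,b}$, use cyclicity of the trace, and then insert \eqref{e-flux1}. The result is \eqref{e-HS}.

The limit exists at regular pairs, because the operators $\Lambda_n$ are localized and continuous in $z$ in trace norm. For $a'<a$, \eqref{e-flux1} gives
\[
\Phi^{a,b}-\Phi^{a',b}=-2\eta\Tr\bigl(\Lambda_b(\bar z)\,G^*\rho(\vartheta_{a'}-\vartheta_a)G\bigr).
\]
The function $\vartheta_{a'}-\vartheta_a$ is a cutoff, so the right side is $O(\eta)$. Independence of $b$ follows likewise from \eqref{e-flux2}. Therefore $\Phi(E,S\omega)=\Phi(E,\omega)$, and ergodicity gives the last claim.
\end{proof}

\begin{thm}[Vanishing of the conductance]\label{t-zero}
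If $\supp\mu$ is infinite, then $\Phi(E)=0$ for almost every $E$.
\end{thm}

\begin{proof}
By Proposition~\ref{p-exist} it suffices to consider an interval $I$ with a barrier $\beta$. If $(\omega,q)$ has distribution $\PP\otimes\mu^{\otimes N}$, then $\omega[q]$ has distribution $\PP$. So by Fubini's theorem, for almost every $E\in I$ we can fix $\omega$ with two properties.
\begin{enumerate}
\item[(i)] For every $N$ and $\mu^{\otimes N}$-almost every $q$, the pair $(E,\omega[q])$ is regular and $\Phi(E,\omega[q])=\Phi(E)$.
\item[(ii)] The conclusion of Proposition~\ref{p-opaque} holds at $E$ for $\beta$ and for $\bar\beta$.
\end{enumerate}

Fix $N$, and take $a,b$ as in \eqref{e-ab}. The operators $\Lambda_a$ and $\Lambda_b$ for $\omega[q]$ do not depend on $q$. Let $\chi$ be the indicator of $X_{(a-1,b+2)}$. Choose one $q^0$ as in (i), and put
\[
A(z)=\chi G_{\omega[q^0]}(z)\chi,\qquad U_q(z)=L_{\omega[q]}(z)-L_{\omega[q^0]}(z).
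\]
The function $U_q(z)$ is supported in the slab of $\chi$. It is holomorphic in $q$ on $\Sigma=\{q\in\CC^N\mid |\Im q_n|<\pi/2\text{ for all }n\}$. With $A=A(E+i0)$ and $U_q=U_q(E)$, define
\[
\mathfrak d(q)=\det\nolimits_p(1+AU_q),\qquad \Gamma(q)=(1+AU_q)^{-1}A\quad\text{if }\mathfrak d(q)\neq0 .
\]
Both $\mathfrak d$ and $\mathfrak d\,\Gamma$ extend holomorphically to all of $\Sigma$.

Suppose that $B(z)=\chi G_{\omega[q]}(z)\chi$ exists for small $\eta>0$ and converges as $\eta\downarrow0$. The resolvent identity gives
\[
\bigl(1+A(z)U_q(z)\bigr)\bigl(1-B(z)U_q(z)\bigr)=1,\qquad \bigl(1+A(z)U_q(z)\bigr)B(z)=A(z).
\]
In the limit, $1+AU_q$ is surjective and hence invertible. Therefore
\begin{equation}\label{e-Gamma}
\mathfrak d(q)\ne0\qquad\text{and}\qquad \chi G_{\omega[q]}(E+i0)\chi=\Gamma(q).
\end{equation}

Now consider
\[
F(q)=\mathfrak d(q)\,\overline{\mathfrak d(\bar q)}\,\Bigl(\Tr\bigl(\Lambda_a(E)\,\Gamma(q)\,\Lambda_b(E)\,\Gamma(\bar q)^*\bigr)-\Phi(E)\Bigr),
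\]
which extends holomorphically to $\Sigma$. By (i) and \eqref{e-Gamma}, $F$ vanishes $\mu^{\otimes N}$-almost everywhere. By continuity it vanishes on $(\supp\mu)^N$. The set $\supp\mu$ has an accumulation point, so the identity theorem, applied to one variable at a time, gives $F\equiv0$.

Take $q=(\beta_1,\dots,\beta_N)$, with $N$ a large multiple of the period. By (ii), \eqref{e-Gamma} holds for $q$ and for $\bar q$. Hence
\[
|\Phi(E)|\le\|\Lambda_a\|_{\cJ_1}\|\Lambda_b\|\,\|\chi_a\Gamma(q)\chi_b\|\,\|\chi_a\Gamma(\bar q)\chi_b\|\le Ce^{-2cN}.
\]
Let $N\to\infty$.
\end{proof}

\section{Decay of the Green's function}\label{s-green}

In this section we prove \eqref{e-decay}. Fix a bounded interval $I$. ``In measure'' refers to the product of Lebesgue measure on $I$ and $\PP$. At a real energy, $G_J(E)$ means the boundary value from above.

We first compare different boundary conditions. Let $J$ and $J'$ contain $(n-1,n+2)$ and have the same right endpoint. Let $f$ be supported in $\{\xi\ge n+2\}$, and put $\psi=G_{J'}f$. Then $G_Jf=\vartheta_n\psi-G_J[-\Delta,\vartheta_n]\psi$. By \eqref{e-cacc},
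\begin{equation}\label{e-cut}
\|\chi_nG_Jf\|\le C\bigl(1+\|\chi_nG_J\chi_n\|\bigr)\,\|\chi_nG_{J'}f\| .
\end{equation}
The same holds with left and right exchanged.

For $\ell\ge3$ put $J_\ell=(-1,\ell+2)$ and $\tau_\ell(z)=\|\chi_0G_{J_\ell}(z)\chi_\ell\|$.

\begin{prp}\label{p-scale}
There is a sequence $(\ell_k)$ such that $\tau_{\ell_k}(E)\to0$ in measure.
\end{prp}

\begin{proof}
Fix $0<\delta<1$, and for small $\eta>0$ put $M=\lfloor\delta^3/\eta\rfloor$. By \eqref{e-HS},
\[
\frac1{M^2}\sum_{-2M\le m<-M}\ \sum_{M\le n<2M}\|\chi_mG(E+i\eta)\chi_n\|^2\le C\delta^{-6}\,\Phi^{0,3}(E+i\eta,\omega).
\]
By Theorem~\ref{t-zero}, the right side tends to $0$ in measure as $\eta\downarrow0$. Apply the concave function $\min(1,\cdot)$ and integrate. By stationarity, the integral of each term depends only on $n-m$. So we can choose $\ell=\ell(\eta)\le4M$, with $\ell\geq2M$, such that $\|\chi_0G(E+i\eta)\chi_\ell\|\to0$ in measure.

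Using \eqref{e-cut} once at each end, we get
\[
\tau_\ell(z)\le C\bigl(1+\|\chi_0G_{(-1,\infty)}(z)\chi_0\|\bigr)\bigl(1+\|\chi_\ell G_{J_\ell}(z)\chi_\ell\|\bigr)\,\|\chi_0G(z)\chi_\ell\| .
\]
The brackets are bounded in measure by Lemma~\ref{l-bv}(b). Hence $\tau_\ell(E+i\eta)\to0$ in measure.

It remains to pass to real energies. The resolvent identity and the spectral theorem give
\[
|\tau_\ell(E)-\tau_\ell(E+i\eta)|\le C\eta\,\|G_{J_\ell}(E)\chi_0\|\,\|G_{J_\ell}(E)\chi_\ell\| .
\]
By Lemma~\ref{l-bv}(c), outside a set of measure $C\delta$ the right side is at most $C\eta\ell/\delta^2\le C\delta$. So for small $\eta$ we have $\tau_{\ell(\eta)}(E)\le C\delta$ outside a set of measure $C\delta$. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of \eqref{e-decay}]
Write $G^{(n)}=G_{(n-1,\infty)}$. Let $f$ be supported in $\{\xi\ge\ell+2\}$, and put $\psi=G^{(0)}f$. Then $(1-\vartheta_\ell)\psi=-G_{J_\ell}[-\Delta,\vartheta_\ell]\psi$. Together with \eqref{e-cacc} and \eqref{e-cut}, this gives
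\begin{equation}\label{e-step}
\|\chi_0G^{(0)}f\|\le A_\ell\,\|\chi_\ell G^{(\ell)}f\|,\qquad A_\ell=C\tau_\ell\bigl(1+\|\chi_\ell G^{(0)}\chi_\ell\|\bigr).
\end{equation}
For $f$ supported in a bounded slab, \eqref{e-cut} and \eqref{e-step} pass to the limit $\eta\downarrow0$ for almost every $(E,\omega)$.

By Proposition~\ref{p-scale} and Lemma~\ref{l-bv}(b), $A_{\ell_k}\to0$ in measure, and the functions $\log^+A_{\ell_k}$ are bounded in $L^2(dE\otimes\PP)$. So $F_\ell=\max(\log A_\ell,-1)$ tends to $-1$ in $L^1(dE\otimes\PP)$ along $(\ell_k)$. Hence for almost every $E\in I$ there is an $\ell$ such that $F_\ell(E,\cdot)$ is integrable and
\[
\EE\,F_\ell(E,\cdot)<-\tfrac12 .
\]
By Lemma~\ref{l-bv}(b) again, for almost every $E$ and all $\ell$ the logarithm of
\[
B_\ell=1+\max_{0\le j\le\ell+2}\bigl(\|\chi_0G\chi_j\|+\|\chi_0G^{(0)}\chi_j\|\bigr)
\]
is $\PP$-integrable. Fix such an $E$ and an $\ell$ as above.

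Let $n\ge m+3$ and $k=\lfloor(n-m-3)/\ell\rfloor$. We use \eqref{e-cut} once and translates of \eqref{e-step} $k$ times, and obtain
\[
\|\chi_mG\chi_n\|\le C\,B_\ell(S^m\omega)\,\exp\Bigl(\sum_{j=0}^{k-1}F_\ell(S^{m+j\ell}\omega)\Bigr)\,B_\ell(S^{m+k\ell}\omega).
\]
Almost surely, $\log B_\ell(S^m\omega)=o(|m|)$ as $|m|\to\infty$. Apply Birkhoff's theorem for $S^{\ell}$ and $S^{-\ell}$ on each residue class modulo $\ell$. It shows that almost surely, for every $\delta>0$, the sum in the exponent is at most $-k/2+\delta(|m|+|n|)+C_\delta$.

This is \eqref{e-decay} with $\gamma(E)=1/(2\ell)$. The case $0\le n-m<3$ is covered by $B_\ell$, and the case $n<m$ follows by symmetry.
\end{proof}

\section{Spectral averaging and localization}\label{s-loc}

A function $\psi$ is \emph{polynomially bounded} if $\|\chi_n\psi\|$ grows at most polynomially in $|n|$. Let $\cN_\omega$ be the set of energies at which \eqref{e-decay} fails for every choice of $\gamma>0$. It is jointly Borel in $(E,\omega)$. By Section~\ref{s-green}, it is almost surely a Lebesgue null set.

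\begin{lem}\label{l-sol}
Let $E\notin\cN_\omega$, and let $U$ be a function with $|U|\le Ce^{-\eps|\xi|}$ for some $\eps>0$. Then every polynomially bounded solution of $(L_\omega(E)+U)\psi=0$ on $\RR$ decays exponentially. If $U=0$, then $\psi=0$.
\end{lem}

\begin{proof}
Put $\zeta=\vartheta_{-R}-\vartheta_R$ with $R\in\NN$. Then $\zeta\psi\in\dom\Delta$, and
\[
L_\omega(E+i\eta)\zeta\psi=-\zeta U\psi+[-\Delta,\zeta]\psi-i\eta\rho\zeta\psi .
\]
Apply $\chi_mG_\omega(E+i\eta)$ and let $\eta\downarrow0$. Then let $R\to\infty$. The commutator term tends to zero by \eqref{e-decay} and \eqref{e-cacc}. We obtain
\[
\|\chi_m\psi\|\le\sum_n\|\chi_mG_\omega(E+i0)\chi_n\|\,\|\chi_nU\psi\| .
\]
Both claims follow from \eqref{e-decay} with small $\delta$.
\end{proof}

Lemma~\ref{l-exp} provides a spectral measure $\sigma_\omega$ of $H_\omega$ such that $\sigma_\omega$-almost every $E$ has a non-zero polynomially bounded solution. By Lemma~\ref{l-sol} with $U=0$, the measure $\sigma_\omega$ is carried by $\cN_\omega$. This completes the proof of Theorem~\ref{t-green}.

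To exclude singular continuous spectrum we need a direction in which the operator is monotone. For RAM with $d\ge3$ a single coupling does not provide one. We therefore move all couplings at once, with slowly decaying weights.

\begin{prp}[Spectral averaging]\label{p-av}
Let $I$ be a bounded open interval, with $\bar I\subset(0,\infty)$ in the case of RAM. Put $\theta=-\delta_0$ for RAP. For RAM put $\theta_n=e^{-\eps|n|}$, with $\eps>0$ small in terms of $I$ and the model. Then for every $\omega\in(\supp\mu)^\ZZ$ and every Borel null set $\cN\subset I$,
\[
\sigma_{\omega+t\theta}(\cN)=0\qquad\text{for almost every }t\in(-\tfrac18,\tfrac18).
\]
\end{prp}

\begin{proof}
We abbreviate the index $\omega+t\theta$ by $t$. For RAM let $O$ be any ball. We claim that
\begin{equation}\label{e-diss}
\Im(z\rho_t-W_t)\ge c\,(\eta+\one_O\Im t)
\end{equation}
for $E\in I$, small $\eta>0$, and complex $t$ with $|t|\le\frac14$ and $\Im t\ge0$.

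For RAP the left side equals $\eta+v\Im t$, so the claim holds. For RAM we work on the slab of $\chi_m$. There
\[
\partial_t\alpha_t=\theta_m\alpha_t+\sum_n(\theta_n-\theta_m)e^{\omega_n+t\theta_n}u_n ,
\]
and the last sum is $O(\eps\theta_m)$ in $C^2$. The potential $W$ is a smooth function of the $2$-jet of $\alpha$, and it does not change when $\alpha$ is multiplied by a constant. Hence $\partial_tW_t=O(\eps\theta_m)$, and
\[
\partial_t(z\rho_t-W_t)=\theta_m\bigl(z\alpha_t+O(\eps)\bigr).
\]
We have $|\arg\alpha_t|\le\frac14$, and $E$ is bounded below by a positive constant. So for small $\eps$ the real part of this derivative is at least $c\theta_m$. Integrating from $\Re t$ to $t$ gives \eqref{e-diss}.

By \eqref{e-diss}, $L_t(z)$ is invertible on the closed half-disc. Let $f\in L^2(O)$, and put $\psi=G_t(z)f$ and $h(t)=\langle f,\psi\rangle$. Then
\[
\Im h(t)=\int\Im(z\rho_t-W_t)|\psi|^2\ge c\,\Im t\,\|\one_O\psi\|^2,\qquad|h(t)|\le\|f\|\,\|\one_O\psi\| .
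\]
So $\Im h$ is a non-negative harmonic function on the half-disc, continuous up to the boundary, and $|h(i/8)|\le C\|f\|^2$. Harmonic measure at $i/8$ dominates a multiple of Lebesgue measure on $(-\frac18,\frac18)$. Therefore
\[
\int_{-1/8}^{1/8}\Im\bigl\langle\rho_t^{-1/2}f,(H_t-E-i\eta)^{-1}\rho_t^{-1/2}f\bigr\rangle\,dt\le C\|f\|^2 ,
\]
uniformly in $E\in I$ and in $\eta$. Thus the $t$-average of the spectral measures of the vectors $\rho_t^{-1/2}f$ has a bounded density on $I$.

Letting $f$ run through a countable dense set, we get $\one_O\one_\cN(H_t)\one_O=0$ for almost every $t$. In the notation of Lemma~\ref{l-exp}, this gives $\one_O\Pi(E)=0$ for $\sigma_t$-almost every $E\in\cN$. But $\Pi(E)\ne0$, and by unique continuation a non-zero solution cannot vanish on $O$. Hence $\sigma_t(\cN)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-loc}]
Let $I$ and $\theta$ be as in Proposition~\ref{p-av}. Call a real configuration \emph{localized} if its operator has pure point spectrum in $I$ and all eigenfunctions with eigenvalue in $I$ decay exponentially. This property is shift invariant.

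Both hypotheses on $\mu$ imply that $\supp\mu$ is infinite. So $\cN_\omega$ is almost surely a null set. By Proposition~\ref{p-av} and Fubini's theorem, there are arbitrarily small $t$ such that
\[
\sigma_{\omega+t\theta}(\cN_\omega\cap I)=0\qquad\text{for $\PP$-almost every }\omega .
\]
Fix such $t$ and $\omega$. For $E\in I\setminus\cN_\omega$, Lemma~\ref{l-sol} applies to $U=L_{\omega+t\theta}(E)-L_\omega(E)$. Combined with Lemma~\ref{l-exp}, it shows that $\sigma_{\omega+t\theta}$-almost every $E\in I$ is an eigenvalue of $H_{\omega+t\theta}$. There are only countably many eigenvalues, so the spectrum in $I$ is pure point. Each eigenvalue in $I$ is an atom of $\sigma_{\omega+t\theta}$ and hence lies outside $\cN_\omega$. So all these eigenfunctions decay exponentially.

Thus the distribution $\PP_t$ of $\omega+t\theta$ is carried by a Borel set of localized configurations. For small $t$, the measures $\PP_t$ and $\PP$ are not mutually singular. For RAP this holds because the absolutely continuous part of $\mu$ is non-zero and translation is continuous in $L^1$. For RAM the total variation distance is at most $|t|\sum_n\theta_n$ times the variation of the density.

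So some Borel set of localized configurations has positive $\PP$-measure. The union of its shifts has full measure by ergodicity.

Finally, we let $I$ run through a countable cover of $\RR$ for RAP, and of $(0,\infty)$ for RAM. In the second case $H_\omega\ge0$, and $0$ is not an eigenvalue because $Y$ has infinite volume. This finishes the proof.
\end{proof}

\appendix
\section{}

\subsection{Local estimates}

Let $\chi$ be the indicator of a bounded slab. Extension by zero embeds $\cQ$ in $H^1(Y)$. So by Weyl's law $\chi\colon\cQ\to L^2$ belongs to $\cJ_p$, and so does its adjoint $(1-\Delta)^{-1}\chi\colon L^2\to\cQ$. For a cutoff $\varphi$, the commutator $[-\Delta,\varphi]$ is bounded from $\cQ$ to $L^2$ and from $L^2$ to $\cQ^*$. Hence
\[
R_\varphi(z)=(1-\Delta)^{-1}\bigl([-\Delta,\varphi]+(1-W+z\rho)\varphi\bigr)\colon L^2\to\cQ
\]
is bounded, and $R_\varphi(z)\psi$ depends only on $\psi$ on $\supp\varphi$.

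\begin{lem}\label{l-local}
If $\psi$ solves $L(z)\psi=f$ on $J$ and the cutoff $\varphi$ is supported in $J$, then
\begin{equation}\label{e-local}
\varphi\psi=R_\varphi(z)\psi+(1-\Delta)^{-1}\varphi f .
\end{equation}
Moreover, there are self-adjoint operators $\Lambda_n(z)=\chi_n\Lambda_n(z)\chi_n$ with $\|\Lambda_n(z)\|_{\cJ_1}\le C$ such that
\begin{equation}\label{e-cacc}
\|[\Delta,\vartheta_n]\psi\|\le C\|\chi_n\psi\|,\qquad j_n(\psi)=\langle\psi,\Lambda_n(z)\psi\rangle
\end{equation}
for all solutions of $L(z)\psi=0$ on $(n-1,n+2)$. The operator $\Lambda_n(z)$ is continuous in $z$ in trace norm, is covariant under translations, and depends only on the coefficients in the slab of $\chi_n$.
\end{lem}

\begin{proof}
Computing $(1-\Delta)(\varphi\psi)$ gives \eqref{e-local}. Choose cutoffs $\varphi_0,\dots,\varphi_{p+1}$ supported in $(n-1,n+2)$, as translates of a fixed family. We require $\varphi_0=1$ near $[n,n+1]$ and $\varphi_{k+1}=1$ near $\supp\varphi_k$. Iterating \eqref{e-local} gives $\varphi_0\psi=R\psi$ with
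\[
R=R_{\varphi_0}(\varphi_2R_{\varphi_1})\cdots(\varphi_{p+1}R_{\varphi_p}).
\]
Each of the $p$ brackets is in $\cJ_p$. So $R=R\chi_n\colon L^2\to\cQ$ is trace class, and it is a polynomial in $z$. This gives the inequality in \eqref{e-cacc}. The current $j_n$ is a bounded Hermitian form on $\cQ$, and we let $\Lambda_n(z)$ be the operator of the form $\psi\mapsto j_n(R\psi)$.
\end{proof}

\subsection{Boundary values of resolvents}

Let $\omega$ be real. The manifold $Y$ has bounded geometry, $W$ is bounded, and $c\le\rho\le C$. By the Nash inequality, the heat kernel of $H_J$ at time $1$ is bounded uniformly in $J$. Consequently
\begin{equation}\label{e-weyl}
\|\one_{(-\infty,\lambda]}(H_J)\chi_n\|_{\cJ_2}^2\le C_\lambda .
\end{equation}

We also use the following classical fact, see \cite[Ch.~II, \S5]{St} and \cite[\S6.1]{Ya}. Let $H$ be self-adjoint and $B,B'\in\cJ_2$. Then $B^*(H-z)^{-1}B'$ is the Cauchy transform of a $\cJ_2$-valued measure of total variation at most $\|B\|_{\cJ_2}\|B'\|_{\cJ_2}$. It has non-tangential limits in $\cJ_2$ almost everywhere, and for all $\eta\ge0$ and $t>0$,
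\[
\bigl|\{E\in\RR\mid\|B^*(H-E-i\eta)^{-1}B'\|_{\cJ_2}>t\}\bigr|\le Ct^{-1}\|B\|_{\cJ_2}\|B'\|_{\cJ_2}.
\]

\begin{lem}\label{l-bv}
Let $\omega$ be a real configuration, $J$ an open interval and $I$ a bounded interval.
\begin{enumerate}
\item[(a)] Let $\chi$ be the indicator of a bounded slab and $\varphi$ a cutoff. Then $\chi G_J(z)\chi$ and $[\Delta,\varphi]G(z)\chi$ have non-tangential limits in $\cJ_p$ at almost every $E$.
\item[(b)] For $0\le\eta\le1$, $t>0$ and all $m,n$,
\[
\bigl|\{E\in I\mid\|\chi_mG_J(E+i\eta)\chi_n\|>t\}\bigr|\le C/t .
\]
\item[(c)] If $J$ has length at most $\ell$, where $\ell\ge1$, and $0<\delta<1$, then
\[
\bigl|\{E\in I\mid\|G_J(E)\chi_n\|^2>C\ell/\delta^2\}\bigr|\le C\delta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Split the spectral resolution of $H_J$ at $\lambda=\sup I+1$. The upper part of $G_J(z)$ is holomorphic near $I$ and bounded from $L^2$ to $\cQ$. For the lower part we use \eqref{e-weyl} and the fact just quoted. This proves (b) and the first claim in (a). The second claim in (a) follows from the first and \eqref{e-local}.

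For (c), let $\lambda_k\le\lambda$ be the eigenvalues of $H_J$, with orthonormal eigenfunctions $\psi_k$, and put $w_k=\|\chi_n\psi_k\|^2$. Then
\[
\|G_J(E)\chi_n\|^2\le C+C\sum_k\frac{w_k}{(\lambda_k-E)^2}.
\]
By \eqref{e-weyl} there are at most $C\ell$ terms, and $\sum_kw_k\le C$. So $\sum_k\sqrt{w_k}\le C\sqrt\ell$. Remove the intervals $|E-\lambda_k|\le\delta\sqrt{w_k/\ell}$, whose total length is at most $C\delta$. The integral of the sum over the remaining energies is at most $2\delta^{-1}\sum_k\sqrt{w_k\ell}\le C\ell/\delta$. Markov's inequality gives (c).
\end{proof}

\subsection{Generalized eigenfunctions}

The following expansion is standard, cf.\ \cite{PSW}. Put $\varpi=(1+\xi^2)^{-1/2}$.

\begin{lem}\label{l-exp}
For real $\omega$, the measure $\sigma_\omega(B)=\Tr(\varpi\one_B(H_\omega)\varpi)$ is locally finite and has the same null sets as the spectral resolution of $H_\omega$. There are operators $\Pi(E)\ge0$ of trace one such that
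\[
\varpi\one_B(H_\omega)\varpi=\int_B\Pi(E)\,d\sigma_\omega(E)
\]
for bounded Borel sets $B$. For $\sigma_\omega$-almost every $E$, each $\psi\in\rho^{-1/2}\varpi^{-1}\ran\Pi(E)$ is a polynomially bounded solution of $L_\omega(E)\psi=0$ on $\RR$.
\end{lem}

\begin{proof}
Local finiteness follows from \eqref{e-weyl}, and $\Pi$ is the Radon--Nikodym derivative. Let $h\in\dom\Delta$ be supported in a bounded slab. The spectral theorem gives $\Pi(E)\varpi^{-1}\rho^{-1/2}L(E)h=0$ for $\sigma_\omega$-almost every $E$. By separability this holds for all such $h$ simultaneously. Hence $\langle\psi,L(E)h\rangle=0$. Take $h=\varphi h'$ with a cutoff $\varphi$ and arbitrary $h'\in\dom\Delta$. This yields $\varphi\psi=R_\varphi(E)\psi\in\cQ$, so $\psi$ is a solution in our sense.
\end{proof}

\end{document}
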